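\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\gS}{\mathfrak{S}}
\newcommand{\tS}{\widetilde{\mathfrak{S}}}
\newcommand{\gU}{\mathfrak{U}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\barF}{\overline{F}}
\newcommand{\barQ}{\overline{Q}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\bd}{\mathrm{bd}}
\newcommand{\inte}{\mathrm{int}}
\newcommand{\mer}{\mathrm{mer}}
\newcommand{\Frob}{\operatorname{Frob}}

\newtheorem{ithm}{Theorem}
\renewcommand{\theithm}{\Alph{ithm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
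\newtheorem{prop}[thm]{Proposition}

\begin{document}
\title{Weight-monodromy for Anderson motives.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the analogue of the weight-monodromy conjecture for pure
Anderson $A$-motives over a local field, with no assumption on their
reduction. We also prove the converse: a rigid analytic $A$-motive whose
Galois representations satisfy the conclusion of the conjecture comes
from a unique pure $A$-motive. This extends the Tate uniformization of
Drinfeld modules to all ranks, dimensions and weights.
\end{abstract}
\maketitle

\section*{Introduction.}

This paper solves the weight-monodromy problem for Anderson's
$A$-motives. If a pure $A$-motive of weight $w$ over a local field has
good reduction, then every eigenvalue of Frobenius on its $\ell$-adic
realization has weight $w$. The problem is to say what purity imposes on
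this representation when the reduction is bad. For algebraic varieties
the expected answer is Deligne's conjecture \cite{De}. Its usual
statement, in terms of a nilpotent operator, cannot be carried over to
$A$-motives. Already for Drinfeld modules wild inertia can have infinite
image (see \cite{Mo}), and a Drinfeld module of rank $3$ with reduction
of rank $2$ has Frobenius weights $0,1/2,1/2$, which are not symmetric
about its weight $1/3$. However, Deligne's conjecture is equivalent to
the assertion that the average Frobenius weight of the representation is
the expected one and that no subrepresentation has a larger average (see
Proposition 4.3.3 and Remark 4.3.7 of \cite{Ec}). We show that in this
form it holds for $A$-motives, and that it characterizes the pure ones.

The following statement summarizes Theorems \ref{thm:wm} and
\ref{thm:converse}.

\begin{ithm}\label{thma}
Let $K$ be a local field over $A$ with residue field $k$ and residual
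characteristic $\gp$.
\begin{enumerate}
\item Let $M$ be a pure $A$-motive of weight $w$ over $K$ and let
$\ell\neq\gp$ be a prime of $A$. If $W$ is a subrepresentation of
$V_\ell(M)\otimes\barQ_\ell$, then $\det(\Frob|W)$ is algebraic and each
of its conjugates $\delta$ satisfies
\[ |\delta|\leq(\#k)^{w\dim W}, \]
with equality if $W$ is the whole space.
\item Conversely, let $N$ be an analytic $A$-motive over $K$. If
$V_\ell(N)$ has this property for one $\ell$ outside a certain finite set
depending on $N$, then $N$ is the analytification of a unique pure
$A$-motive of weight $w$.
\end{enumerate}
\end{ithm}

(The terms used here are defined in Section \ref{sec:motives}.) For
Drinfeld modules the role of both parts is played by Drinfeld's Tate
uniformization (Section 7 of \cite{Dr}). Beyond that case the closest
earlier work is Gardeyn's. In \cite{Ga1} he proved a semistable
reduction theorem for analytic motives, valid away from a finite set of
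primes which can be strictly larger than $\{\gp\}$ (see Section 4 of
\cite{HH}). In \cite{Ga2} he studied analytic morphisms between pure
$t$-motives and the constraints that they put on the weights. We claim no
novelty for the uniqueness in (2), which we prove only for completeness.
As far as we know, neither the inequality in (1) for arbitrary
subrepresentations nor the existence in (2) was previously known. Note
that (1) holds at Gardeyn's exceptional primes as well. Our arguments
need coefficients of characteristic $p$, and they do not bear on
Deligne's original conjecture.

The proof consists in viewing $N$ as a linear Mahler equation $D$ whose
field of constants is a global field. For the notion of the exponents of
such an equation we refer to \cite{Ro}. We compare the submodules of $D$
with the subrepresentations of $V_\ell(N)$ by adapting Fontaine's
treatment of representations of finite height \cite{Fo}. At $\infty$ we
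compare them with the submodules of a module over the Robba ring, that is,
of a $\sigma$-bundle in the sense of Hartl and Pink \cite{HP}, \cite{Ha}.
Part (2) then follows from Kedlaya's slope filtration theorem \cite{Ke}.
The idea of using that theorem to turn a numerical condition into an
existence statement is taken from Berger's proof \cite{Be} that weakly
admissible modules are admissible.

\subsection*{Notation and terminology.}

Let $C$ be a smooth, projective, geometrically connected curve over
$\F_q$ with function field $Q$, let $\infty$ be a closed point of $C$,
and let $A$ be the ring of functions regular away from $\infty$. By a
prime of $A$ we mean a maximal ideal. We write $Q_\ell$ and $Q_\infty$
for completions, $A_\ell$ and $\cO_\infty$ for their rings of integers,
and a bar for an algebraic closure. The absolute value on $\barQ_\infty$
is normalized by $|a|=\#(A/a)$ for $0\neq a\in A$. The \emph{conjugates}
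of an element algebraic over $Q$ are the roots in $\barQ_\infty$ of its
minimal polynomial.

Let $k$ be a field with $s=q^f$ elements and let $K=k((\pi))$, with ring
of integers $\cO_K$, separable closure $K^\sep$ and absolute Galois group
$G_K$. The symbol $\Frob$ stands for any element of $G_K$ which lifts the
geometric Frobenius of $k$. We fix an $\F_q$-algebra map
$\gamma:A\to\cO_K$, not necessarily injective, and put
$\gp=\gamma^{-1}(\pi\cO_K)$. We set
\[ A_K=A\otimes_{\F_q}K\ \subset\ \widehat A_K=(A\otimes_{\F_q}k)((\pi)), \]
and we let $J\subset A_K$ be the ideal generated by the elements
$a\otimes1-1\otimes\gamma(a)$. On these rings and their completions,
$\sigma$ denotes the continuous endomorphism which is the identity on $A$
and the $q$-th power map on $K$ (or $K^\sep$). We write
$A_\ell\hot K^\sep=\varprojlim_n(A/\ell^n)\otimes_{\F_q}K^\sep$, we define
$\cO_\infty\hot K$ in the same way, and we put
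$Q_\infty\hot K=Q_\infty\otimes_{\cO_\infty}(\cO_\infty\hot K)$.

The \emph{leading coefficient} of a non-zero Laurent series is the
coefficient of its term of lowest degree. A vector in an exterior power
is \emph{decomposable} if it satisfies the Pl\"ucker relations. For
Kiehl's gluing theorem and for rigid analytic GAGA we refer to \cite{FP}.

\section{Anderson motives and their Galois representations}
\label{sec:motives}

We begin with the basic definitions, for which see \cite{An}, \cite{HJ}
and \cite{HH}. An \emph{$A$-motive} over $K$ is a finitely generated
projective $A_K$-module $M$ together with an isomorphism
\[ \tau:(\sigma^*M)[J^{-1}]\longrightarrow M[J^{-1}]. \]
Morphisms are linear maps commuting with $\tau$. An \emph{analytic
$A$-motive} is defined in the same way with $\widehat A_K$ in place of
$A_K$, and we write $M^\an=M\otimes_{A_K}\widehat A_K$. Both kinds of
motive have duals and exterior powers.

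An $A$-motive $M$ is \emph{pure of weight $w\in\Q$} if there are an
integer $b\geq1$, an element $c\in Q_\infty$ with $|c|=q^{bw}$, and an
$\cO_\infty\hot K$-lattice $\Lambda$ in $M\otimes_{A_K}(Q_\infty\hot K)$
such that
\[ \tau^b(\sigma^{b*}\Lambda)=c\Lambda. \]
For instance, the motive of a Drinfeld module of rank $r$ is pure of
weight $1/r$. If $M$ is pure of weight $w$ then its dual is pure of
weight $-w$.

If $N$ is an analytic $A$-motive and $\ell\neq\gp$, then $J$ generates
the unit ideal of $A_\ell\hot K^\sep$ and we set
\[ V_\ell(N)=\bigl(N\otimes_{\widehat A_K}(A_\ell\hot K^\sep)\bigr)^{\tau=1}
\otimes_{A_\ell}Q_\ell. \]
By Lang's theorem the module inside the brackets has a basis fixed by
$\tau$. Thus $V_\ell(N)$ is a continuous representation of $G_K$ whose
dimension is the rank of $N$, and $V_\ell$ commutes with duals and
exterior powers. For an $A$-motive $M$ we put $V_\ell(M)=V_\ell(M^\an)$.

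Let $V$ be a continuous representation of $G_K$ on a finite dimensional
$Q_\ell$-vector space. We call $V$ \emph{monodromy-pure of weight $w$}
if, for every $G_K$-stable subspace $W\subset V\otimes\barQ_\ell$ and
every choice of $\Frob$,
\begin{itemize}
\item $\det(\Frob|W)$ is algebraic over $Q$; and
\item each of its conjugates has absolute value at most $s^{w\dim W}$,
with equality when $W=V\otimes\barQ_\ell$.
\end{itemize}

Here are our two theorems.

\begin{thm}\label{thm:wm}
If $M$ is a pure $A$-motive of weight $w$ over $K$, then $V_\ell(M)$ is
monodromy-pure of weight $w$ for every $\ell\neq\gp$.
\end{thm}

\begin{thm}\label{thm:converse}
Let $N$ be an analytic $A$-motive over $K$. There is a finite set of
primes $\Sigma$, containing $\gp$, such that for $\ell\notin\Sigma$ and
$w\in\Q$ the following are equivalent.
\begin{enumerate}
\item $V_\ell(N)$ is monodromy-pure of weight $w$.
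\item $N\cong M^\an$ for a pure $A$-motive $M$ of weight $w$ over $K$.
\end{enumerate}
The functor $M\mapsto M^\an$ is fully faithful on pure $A$-motives of
weight $w$, so $M$ is unique.
\end{thm}

We note some consequences straight away. The first is the expected bound
for the Euler factors at places of bad reduction, and the last constructs
pure motives from degeneration data.

\begin{cor}\label{cor:main}
Let $M_1$ and $M_2$ be non-zero pure $A$-motives over $K$, of ranks
$r_1,r_2$ and weights $w_1,w_2$, and let $\ell\neq\gp$.
\begin{enumerate}
\item The eigenvalues of $\Frob$ on the inertia invariants of
$V_\ell(M_1)$ are algebraic, and their conjugates have absolute value at
most $s^{w_1}$.
\item If $w_1>w_2$, then every $G_K$-equivariant map
$V_\ell(M_1)\to V_\ell(M_2)$ is zero.
\item Suppose that $w_1<w_2$ and that $0\to M_1^\an\to N\to M_2^\an\to0$
is an exact sequence of analytic $A$-motives. Suppose also that
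$\ell\notin\Sigma$ and that every subrepresentation of
$V_\ell(N)\otimes\barQ_\ell$ either contains or is contained in
$V_\ell(M_1)\otimes\barQ_\ell$. Then $N$ is the analytification of a pure
$A$-motive of weight $w=(r_1w_1+r_2w_2)/(r_1+r_2)$.
\end{enumerate}
\end{cor}

\begin{proof}
An eigenvector of $\Frob$ in the inertia invariants spans a stable line,
so Theorem \ref{thm:wm} gives (1). By the same theorem a non-zero image
in (2) would have average weight at least $w_1$ and at most $w_2$. In
(3), a subrepresentation of the second kind has average weight at most
$w_1<w$. One of the first kind, of dimension $r_1+d$, has total weight at
most $r_1w_1+dw_2\leq(r_1+d)w$, with equality throughout if $d=r_2$. So
Theorem \ref{thm:converse} applies.
\end{proof}

The two theorems are proved in Section \ref{sec:proof}. Until then we
work with the projective line.

\section{Notation and running assumptions}
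\label{sec:notation}

The following conventions apply in Sections \ref{sec:mahler} to
\ref{sec:robba}.
\begin{itemize}
\item $A=\F_q[t]$, $\theta=\gamma(t)$ and $z=1/t$. Thus $J=(t-\theta)$
and $|t|=q$, and $\widehat A_K=k[t]((\pi))$ is the Tate algebra
$K\langle t\rangle$.
\item $F=k(t)$ and $F_\infty=k((z))$. The absolute value $|\;|$ of $Q$
has a unique extension to $F$, and $F_\infty$ is the completion.
\item $P\in\F_q[t]$ is the monic generator of $\gp$, and $B=k[t][1/P]$.
\item For a field $\Omega\supset k$, $\varphi$ is the continuous
$\Omega$-linear endomorphism of $\Omega((\pi))$ with
$\varphi(\pi)=\pi^s$. On $F((\pi))$ it equals $\sigma^f$.
\item $N$ is an analytic $A$-motive of rank $r\geq1$. It is free, because
$K\langle t\rangle$ is a principal ideal domain. In a chosen basis $\tau$
acts on column vectors by $x\mapsto T\sigma(x)$.
\item $T_j=T\sigma(T)\cdots\sigma^{j-1}(T)$ is the matrix of $\tau^j$,
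and $\Phi=T_f$. We write $\Phi^{(d)}$ for the $d$-th exterior power of
$\Phi$.
\end{itemize}
A change of basis $g$ replaces $T$ by $g^{-1}T\sigma(g)$. Modulo $\pi$,
each $t-\theta^{q^i}$ is a divisor of $P$ in $k[t]$. These elements are
therefore units in $B[[\pi]]$, and so
\[ T,\ \Phi\in GL_r(B((\pi))). \]

\section{Mahler modules}
\label{sec:mahler}

A \emph{Mahler module} over $\Omega$ is a finite dimensional
$\Omega((\pi))$-vector space with a $\varphi$-semilinear endomorphism
whose matrix is invertible. A \emph{submodule} is a stable subspace.
Submodules and quotients are again Mahler modules. If $E$ is a Mahler
module, let $\delta(E)\in\Omega^\times$ be the leading coefficient of the
determinant of this matrix. It is independent of the basis, since
$\varphi(u)/u$ has leading coefficient $1$ for all
$u\in\Omega((\pi))^\times$, and it is multiplicative in short exact
sequences.

For a field $\Omega\supset F$ we let $D_\Omega=D(N)_\Omega$ be the Mahler
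module $N\otimes\Omega((\pi))$, with endomorphism
$x\mapsto\Phi\varphi(x)$.

Let $\Psi\in GL_n(F((\pi)))$. A non-zero $x\in\Omega((\pi))^n$ will be
called an \emph{eigenvector of $\Psi$ with exponent
$\alpha\in\Omega^\times$} if
\begin{equation}\label{eq:eigen}
\Psi\varphi(x)=\alpha\pi^mx
\end{equation}
for some $m\in\Z$.

\begin{lem}\label{lem:plucker}
If $E\subset D_\Omega$ is a submodule of rank $d\geq1$, then $\wedge^dE$
is spanned by an eigenvector of $\Phi^{(d)}$ with exponent $\delta(E)$.
Conversely, a decomposable eigenvector of $\Phi^{(d)}$ with exponent
$\alpha$ spans $\wedge^dE$ for a submodule $E$ with $\delta(E)=\alpha$.
\end{lem}

\begin{proof}
If $x'$ spans $\wedge^dE$, then
$\Phi^{(d)}\varphi(x')=\delta(E)\pi^mux'$ with
$u\in1+\pi\Omega[[\pi]]$, and we may take
$x=x'\prod_{j\geq0}\varphi^j(u)$. The converse holds because a subspace
is determined by its Pl\"ucker line.
\end{proof}

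\begin{lem}\label{lem:eigen}
Let $\Psi\in GL_n(F((\pi)))$, put
$\Psi_j=\Psi\varphi(\Psi)\cdots\varphi^{j-1}(\Psi)$, and let
$x=\sum_ix_i\pi^i$ be an eigenvector of $\Psi$ over $\Omega$ with
exponent $\alpha$.
\begin{enumerate}
\item $\alpha$ is a root of one of finitely many non-zero polynomials
over $F$ which depend only on $\Psi$.
\item If a subring $\Omega_0\subset\Omega$ contains $\alpha^{-1}$ and all
coefficients of $\Psi$, then the coordinates of the $x_i$ generate a
finitely generated $\Omega_0$-module.
\end{enumerate}
Suppose further that $\Omega$ has a non-archimedean absolute value.
\begin{enumerate}
\setcounter{enumi}{2}
\item If all coefficients of $\Psi_j$ have absolute value at most
$c_0c^j$, for all $j$, then $|\alpha|\leq c$.
\item If $\Psi$ converges for $0<|\pi|<1$, then so does $x$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\Psi=\sum_{a\geq-\nu}\Psi^{[a]}\pi^a$ with $\nu\geq0$, and put
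$m_j=m(1+s+\dots+s^{j-1})$. Iterating \eqref{eq:eigen} gives
\begin{equation}\label{eq:iterate}
\Psi_j\varphi^j(x)=\alpha^j\pi^{m_j}x.
\end{equation}

(1) For each of the $n$ standard row vectors $e$, fix a non-trivial
relation $\sum_{j=0}^na_j\,e\Psi_j^{-1}=0$ with $a_j\in F((\pi))$. Choose
$e$ with $u=ex\neq0$. By \eqref{eq:iterate},
\[ \sum_{j=0}^na_j\alpha^{-j}\pi^{-m_j}\varphi^j(u)=0. \]
All the $\varphi^j(u)$ have the same leading coefficient. The terms of
lowest degree therefore give $\sum_{j\in I}a_j'\alpha^{-j}=0$, where $I$
is a non-empty set of indices with $a_j\neq0$ and $a_j'\in F^\times$ is
the leading coefficient of $a_j$. There are finitely many choices of $e$
and $I$.

(2) Equation \eqref{eq:eigen} says that
\begin{equation}\label{eq:recursion}
x_i=\alpha^{-1}\sum_{j\leq(i+m+\nu)/s}\Psi^{[i+m-sj]}x_j.
\end{equation}
When $i$ is large, only indices $j<i$ occur on the right.

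(3) Fix $i_0$ with $x_{i_0}\neq0$. The matrix $\Psi_j$ has a pole of
order at most $\nu s^j$, and $|m_j|\leq|m|s^j$. (For integers we use the
ordinary absolute value.) Hence the coefficient of $\pi^{m_j+i_0}$ on the
left of \eqref{eq:iterate} involves only those $x_i$ with
$i\leq i_1:=\nu+|m|+|i_0|$, a bound which is independent of $j$. So
\[ |\alpha|^j\|x_{i_0}\|\leq c_0c^j\max_{i\leq i_1}\|x_i\| \]
for all $j$, and $|\alpha|\leq c$.

(4) Fix $0<\rho<1$. The numbers $\|\Psi^{[a]}\|\rho^a$ are bounded, so by
\eqref{eq:recursion} there is a constant $c_1$ such that
\[ \|x_i\|\rho^i\leq\max_{j<i}\ c_1\rho^{(s-1)j}\cdot\|x_j\|\rho^j \]
for large $i$. We have $c_1\rho^{(s-1)j}\leq1$ for large $j$, so
$\|x_i\|\rho^i$ is bounded, by induction. As $\rho$ was arbitrary, $x$
converges.
\end{proof}

\begin{cor}\label{cor:algebraic}
Let $\Omega$ be a field containing $\barF$.
\begin{enumerate}
\item As $E$ runs over the submodules of $D_\Omega$, the elements
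$\delta(E)$ form a finite subset of $\barF^\times$.
\item For each submodule $E$ of $D_\Omega$ there is a submodule of
$D_{\barF}$ with the same rank and the same $\delta$.
\end{enumerate}
\end{cor}

\begin{proof}
The first part follows from Lemmas \ref{lem:plucker} and
\ref{lem:eigen}(1). For the second, we may suppose that $E$ has rank
$d\geq1$. Let $x$ be an eigenvector spanning $\wedge^dE$. By Lemma
\ref{lem:eigen}(2) its coefficients generate a finitely generated algebra
over $F(\delta(E))$. By the Nullstellensatz this algebra has an
$F(\delta(E))$-homomorphism to $\barF$ which does not kill all of them.
The image of $x$ is a decomposable eigenvector with the same exponent.
\end{proof}

We will call a Mahler module $E_0$ over $\barF$ \emph{pure of weight $w$}
if, for every submodule $E\subset E_0$ and every extension of $|\;|$ to
$\barF$,
\[ |\delta(E)|\leq s^{w\operatorname{rank}E}, \]
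with equality for $E=E_0$. A direct sum of such modules is pure of weight
$w$, because a submodule of the sum has a filtration whose graded pieces
embed in the summands. By Corollary \ref{cor:algebraic}, if $D_{\barF}$
is pure then the same inequality holds for the submodules of any
$D_\Omega$.

\begin{prop}\label{prop:Dpure}
If $N=M^\an$ with $M$ pure of weight $w$, then $D_{\barF}$ is pure of
weight $w$.
\end{prop}

\begin{proof}
We use a basis of $M$ over $K[t]$, so that
$T\in GL_r(K[t][(t-\theta)^{-1}])$. The ring
\[ S=k[[\pi,z]][1/\pi z] \]
contains $K[t]$, and $t-\theta^{q^i}=z^{-1}(1-\theta^{q^i}z)$ is a unit
in it. So each $T_j$ has entries in $S$. Now $S$ is a subring both of
$F_\infty((\pi))$ and of $Q_\infty\hot K=K((z))$. Moreover, if $u\in S$,
then the largest absolute value of a coefficient of $u$ in
$F_\infty((\pi))$ is equal to its $z$-adic absolute value
$\|u\|=q^{-\operatorname{ord}_zu}$ in $K((z))$.

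Since $M$ is pure, there is $g\in GL_r(K((z)))$ with
$g^{-1}T_b\sigma^b(g)\in c\cdot GL_r(K[[z]])$, where $|c|=q^{bw}$. As
$\sigma$ preserves $\|\;\|$, it follows that
\[ \|T_j\|\leq c_0q^{jw}\quad\text{for all }j,
\qquad\text{and}\qquad\|\det T\|=q^{rw}, \]
for some constant $c_0$. For $\Psi=\Phi^{(d)}$ we have
$\Psi_j=\wedge^dT_{fj}$, whose coefficients are therefore bounded by
$c_0^ds^{jdw}$. Lemmas \ref{lem:plucker} and \ref{lem:eigen}(3) now give
$|\delta(E)|\leq s^{dw}$ for every submodule $E$ of rank $d$.

Finally $\det T\in K^\times(t-\theta)^h$ for some integer $h$, and the
formula for $\|\det T\|$ shows that $h=rw$. Thus $\delta(D_{\barF})$ is,
up to an element of $k^\times$, the $h$-th power of a product of $f$
linear polynomials in $t$. Its absolute value is $q^{fh}=s^{rw}$.
\end{proof}

\section{Relating $V_\ell(N)$ to the Mahler module}
\label{sec:galois}

Let $\ell\neq\gp$ and fix a $Q$-embedding
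$\barF\hookrightarrow\barQ_\ell$. Let $L\subset\barQ_\ell$ be a finite
extension of $Q_\ell$ containing $F$, and write its ring of integers as
$\cO_L=k_L[[y]]$. Note that $B\subset\cO_L$. We will use the rings
\[ \gS=\cO_L[[\pi]]\ \subset\ \tS=(\cO_{K^\sep}\otimes_kk_L)[[y]]\
\subset\ \cE=(K^\sep\otimes_kk_L)[[y]]. \]
We let $G_K$ and $\varphi$ act $\cO_L$-linearly on $\cE$, with $\varphi$
acting on $K^\sep$ by the $s$-th power map. Then $\tS^{G_K}=\gS$ and
$\cE^{\varphi=1}=\cO_L$. Fix $\varpi\in K^\sep$ with $\varpi^{s-1}=\pi$.
Then $\varphi(\varpi)=\pi\varpi$, and $G_K$ multiplies $\varpi$ by
elements of $k^\times$. We also choose a $k$-embedding
$k_L\hookrightarrow K^\sep$. It gives a homomorphism from $\cE$ to the
field $\mathcal K=K^\sep((y))$, which is injective on
$\gS[1/\pi]=\cO_L((\pi))$.

The image under $A_\ell\hot K^\sep\to\cE$ of a basis fixed by $\tau$ is a
matrix $Y\in GL_r(\cE)$ with $\Phi\varphi(Y)=Y$. The set
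\[ \mathbf T=\{v\in\cE^r:\Phi\varphi(v)=v\}=Y\cO_L^r \]
is a $G_K$-stable lattice in $V_\ell(N)\otimes L$, and in the same way
$\wedge^d\mathbf T$ is the set of solutions of
$\Phi^{(d)}\varphi(v)=v$.

\begin{lem}\label{lem:periods}
The matrix $Y$ lies in $GL_r(\tS[1/\pi])$.
\end{lem}

\begin{proof}
Choose $\nu\geq0$ such that $\pi^\nu\Phi$ and $\pi^\nu\Phi^{-1}$ have
entries in $\gS$. Expand the entries of $Y$ modulo $y^j$ in a $k$-basis
of $\cO_L/y^j$, and let $\mu$ be the least $\pi$-adic valuation of the
resulting elements of $K^\sep$. The equation $\varphi(Y)=\Phi^{-1}Y$
gives $s\mu\geq\mu-\nu$, so $\mu\geq-\nu$. This holds for all $j$, so
$\pi^\nu Y$ has entries in $\tS$. The equation
$\varphi(Y^{-1})=Y^{-1}\Phi$ gives the same bound for $Y^{-1}$.
\end{proof}

\begin{prop}\label{prop:WtoE}
Let $W$ be a subrepresentation of $V_\ell(N)\otimes\barQ_\ell$ of
dimension $d\geq1$. Then there is a submodule $E\subset D_{\barQ_\ell}$
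of rank $d$ such that $\det(\Frob|W)\in k^\times\delta(E)$.
\end{prop}

\begin{proof}
Choose $L$ so that $W$ is defined over $L$. Let $v$ be a generator of
$\wedge^dW\cap\wedge^d\mathbf T$, and let $\chi:G_K\to\cO_L^\times$ be
the character by which $G_K$ acts on $v$. Then $v=(\wedge^dY)v_0$ for a
primitive vector $v_0$ over $\cO_L$. By Lemma \ref{lem:periods}, the
coordinates of $v$ lie in $\tS[1/\pi]$ and generate its unit ideal.

Consider the $\gS$-module
\[ \gU=\{u\in\tS:\ hu=\chi(h)u\text{ for all }h\in G_K\}. \]
We claim that it is cyclic. As $\gU\cap y\tS=y\gU$, the quotient
$\gU/y\gU$ embeds in the $\bar\chi$-eigenspace of
$\cO_{K^\sep}\otimes_kk_L$, where $\bar\chi=\chi\bmod y$. This eigenspace
is a torsion free module over $\gS/y=k_L[[\pi]]$. It is finitely
generated, being contained in $\cO_{K'}\otimes_kk_L$ for the finite
extension $K'/K$ cut out by $\bar\chi$. It has rank one, because by
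Galois descent the $\bar\chi$-eigenspace of $K^\sep\otimes_kk_L$ has
dimension one over $k_L((\pi))$. So $\gU/y\gU$ is cyclic. Since $\gS$ is
$y$-adically complete and $\gU$ is $y$-adically separated, a lift $u_0$
of a generator generates $\gU$.

It follows that $v=u_0x$ for a vector $x$ over $\cO_L((\pi))$, and that
$u_0$ is a unit of $\tS[1/\pi]$. The vector $x$ is decomposable because
$v$ is, and
\[ \Phi^{(d)}\varphi(x)=\lambda x,\qquad\lambda=u_0/\varphi(u_0). \]
Here $\lambda$ is a $G_K$-invariant unit, so it lies in
$\cO_L((\pi))^\times$. Write $\lambda=\alpha\pi^m\lambda'$ with
$\alpha\in\cO_L^\times$ and $\lambda'\in1+\pi\gS$. After multiplying $x$,
and dividing $u_0$, by $\prod_{j\geq0}\varphi^j(\lambda')$, we may assume
that $\lambda'=1$. By Lemma \ref{lem:plucker}, $x$ defines a submodule
$E$ of rank $d$ with $\delta(E)=\alpha$.

It remains to compute $\chi(\Frob)$. The unit $u_1=\varpi^mu_0$ satisfies
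$\varphi(u_1)=\alpha^{-1}u_1$. Modulo any power of $y$ it is therefore
fixed by a power of $\varphi$, so $u_1\in(\bar k\otimes_kk_L)[[y]]$. On
this ring $\Frob$ acts as $\varphi^{-1}$. Hence $\Frob(u_1)=\alpha u_1$,
and $\chi(\Frob)\in k^\times\alpha$.
\end{proof}

\begin{prop}\label{prop:EtoW}
Let $E\subset D_{\barF}$ be a submodule of rank $d\geq1$ such that
$\delta(E)$ is a unit in $\barQ_\ell$. Then there is a subrepresentation
$W\subset V_\ell(N)\otimes\barQ_\ell$ of dimension $d$ with
$\det(\Frob|W)\in k^\times\delta(E)$. Any endomorphism of $N$ which acts
on $E$ by a scalar in $\barF$ acts on $W$ by the same scalar.
\end{prop}

\begin{proof}
Put $\alpha=\delta(E)$ and let $x$ span $\wedge^dE$, with
$\Phi^{(d)}\varphi(x)=\alpha\pi^mx$. Apply Lemma \ref{lem:eigen}(2) with
$\Omega_0=B[\alpha^{-1}]$. It shows that the coefficients of $x$ lie in a
finite extension of $F$ and are bounded in $\barQ_\ell$. So, for a
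suitable $L$ and after scaling $x$ by a constant, $x$ has coordinates in
$\cO_L((\pi))$.

By Lang's theorem there is a unit $u_1\in(\bar k\otimes_kk_L)[[y]]$ with
$\varphi(u_1)=\alpha^{-1}u_1$. It is unique up to $\cO_L^\times$, so
$G_K$ acts on it by a character, and $\Frob(u_1)=\alpha u_1$. The vector
$v=u_1\varpi^{-m}x$ satisfies $\Phi^{(d)}\varphi(v)=v$, so it lies in
$\wedge^d\mathbf T$. It spans a $G_K$-stable line on which $\Frob$ acts
by an element of $k^\times\alpha$. Over $\mathcal K$ it is a non-zero
multiple of $x$, and $\mathbf T\otimes\mathcal K=\mathcal K^r$. Hence $v$
is decomposable in $\wedge^d\mathbf T$, and it defines the required $W$.

For the last assertion, enlarge $L$ to contain the scalar. The subspace
$E$ is defined over the fraction field of $\cO_L((\pi))$, and over
$\mathcal K$ it has the same span as $W$.
\end{proof}

Let $\Sigma(N)$ be the set consisting of $\gp$ and of those $\ell$ for
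which some $\delta(E)$, with $E\subset D_{\barF}$, fails to be a unit at
some place above $\ell$. It is finite by Corollary \ref{cor:algebraic}.

\begin{cor}\label{cor:compare}
If $D_{\barF}$ is pure of weight $w$, then $V_\ell(N)$ is monodromy-pure
of weight $w$ for every $\ell\neq\gp$. If $V_\ell(N)$ is monodromy-pure
of weight $w$ for one $\ell\notin\Sigma(N)$, then $D_{\barF}$ is pure of
weight $w$.
\end{cor}

\begin{proof}
The extensions of $|\;|$ to $\barF$ are the absolute values induced by
$Q$-embeddings $\barF\hookrightarrow\barQ_\infty$. The first assertion
now follows from Proposition \ref{prop:WtoE} and Corollary
\ref{cor:algebraic}, and the second from Proposition \ref{prop:EtoW}. In
each case the required equality is the case $d=r$.
\end{proof}

\section{Extension to the affine line}
\label{sec:entire}

The motive $N$ is given only on the closed unit disc. In this section we
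spread it out. Let $H\subset K\langle t\rangle$ be the ring of entire
functions of $t$ over $K$, and let $X_R$ be the disc $|t|\leq R$ over
$K$, where $R$ is a rational power of $|\pi|$. (In this section only,
$|\;|$ is an absolute value of $K$.)

The ring $\cO(X_R)$ is a principal ideal domain, so every vector bundle
on $X_R$ is trivial. We use this in the following form: if $X_R$ is the
union of two affinoid subdomains $Z_1$ and $Z_2$, then any element of
$GL_r(\cO(Z_1\cap Z_2))$ can be written as $g_1g_2$ with
$g_i\in GL_r(\cO(Z_i))$. We also use the fact that every vector bundle on
the analytic affine line over $K$ is trivial \cite{Gr}.

\begin{prop}\label{prop:entire}
There is a basis of $N$ for which $T\in GL_r(H[(t-\theta)^{-1}])$.
\end{prop}

\begin{proof}
Let us say that a basis is \emph{good on $X_R$} if the matrix of $\tau$
lies in $GL_r(\cO(X_R)[(t-\theta)^{-1}])$. For $R\geq1$ let
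$U_R\subset X_R$ be the affinoid on which $|P(t)|\geq1$. Then
\[ X_R=X_1\cup U_R,\qquad X_1\cap U_R=U_1,\qquad\cO(U_1)=B((\pi)), \]
and $t-\theta$ is a unit on $U_R$. The formula
$(\sigma u)(\xi^q)=u(\xi)^q$ shows that $\sigma$ maps $\cO(X_R)$ into
$\cO(X_{R^q})$ and $\cO(U_R)$ into $\cO(U_{R^q})$.

We first find a basis which is good on some $X_R$ with $R>1$. Let
$\nu\geq0$ bound the order of the poles in $\pi$ of $T$ and $T^{-1}$,
regarded as matrices over $B((\pi))$. Choose $a>2\nu$, and let $T'$ be
obtained from $T$ by discarding the terms of degree at least $a+\nu$.
Then $TT'^{-1}\equiv1\bmod\pi^a$, and $T'^{-1}$ has a pole of order at
most $\nu$. Since $qa'-2\nu>a'$ for all $a'\geq a$, the map
$g\mapsto T\sigma(g)T'^{-1}$ is a contraction of
$1+\pi^aM_r(B[[\pi]])$. Its fixed point $g$ satisfies
$g^{-1}T\sigma(g)=T'$.

The entries of $T'$ lie in $K[t][1/P]$, and $\det T'$ has no zero on
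$U_1$. So $T'\in GL_r(\cO(U_R))$ for some $R>1$. Write $g=g_1g_2$ with
$g_1\in GL_r(\cO(X_1))$ and $g_2\in GL_r(\cO(U_R))$. Then
\[ g_1^{-1}T\sigma(g_1)=g_2T'\sigma(g_2)^{-1}. \]
The left side is invertible on $X_1$ away from $\theta$, where it is
meromorphic, and the right side is invertible on $U_R$. So changing the
basis by $g_1$ makes it good on $X_R$.

Now suppose that a basis is good on $X_R$ with $R>1$. On the circle
$|t|=R$ write $T=g_1g_2$, with $g_1$ invertible on $X_R$ and $g_2$
invertible on the annulus $R\leq|t|\leq R^q$. Then
\[ g_1^{-1}T\sigma(g_1)=g_2\sigma(g_1), \]
and the right side is invertible on this annulus. So changing the basis
by $g_1\in GL_r(\cO(X_R))$ makes it good on $X_{R^q}$.

Repeating this step, we get bases of $N$ which are good on the discs
$X_{R^{q^j}}$, and the transition matrices between them define a vector
bundle on the affine line. A global basis of this bundle is a basis of
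$N$ which is good on all of these discs.
\end{proof}

\section{The Robba ring at infinity}
\label{sec:robba}

A function on the region $1<|t|<\infty$ over $K$ is a series
$\sum c_{ij}\pi^iz^j$, with $c_{ij}\in k$, such that $i+\epsilon j$ tends
to $+\infty$ on its support for every $\epsilon>0$. This condition is
symmetric in $i$ and $j$. So these functions are also the analytic
functions on the punctured disc $0<|\pi|<1$ over $F_\infty$, and we take
the second point of view. We will need the following rings.
\begin{itemize}
\item $\cA$ is the ring just described, and $\cA^\mer\subset\cA$ is the
subring of functions which are meromorphic at $\pi=0$. Thus $\cA^\mer$ is
also a subring of $F_\infty((\pi))$. We have
$H=k[t]((\pi))\cap\cA^\mer$, and each $t-\theta^{q^i}$ is a unit in
$\cA^\mer$.
\item $\cA_\rho$ is the ring of functions on $\rho\leq|\pi|<1$, and
$\cR=\bigcup_\rho\cA_\rho$ is the Robba ring over $F_\infty$. Over $K$ it
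is the ring of germs of functions on punctured neighbourhoods of
$t=\infty$.
\item $\cR^\inte\subset\cR^\bd\subset\cR$ are the subrings of series in
$\pi$ with integral, respectively bounded, coefficients. Over $K$ they
consist of the germs which are holomorphic, respectively meromorphic, at
$t=\infty$. In particular $\cR^\bd$ is a subfield of $K((z))$, and
$\cR^\inte=\cR^\bd\cap K[[z]]$.
\end{itemize}
By Lazard's theorems \cite{La}, every divisor on the punctured disc is
principal, $\cR$ is a B\'ezout domain, and $\cR^\times=(\cR^\bd)^\times$.

The endomorphism $\sigma$ of $\cR$ is isometric on $F_\infty$ and sends
$\pi$ to $\pi^q$. It is therefore a relative Frobenius lift in the sense
of \cite{Ke}, where the coefficient field may have any characteristic. A
\emph{$\sigma$-module} is a finite free $\cR$-module with a
$\sigma$-semilinear endomorphism $\tau$ whose matrix is invertible. Its
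\emph{slope} is the $z$-adic valuation of the determinant of this matrix,
divided by the rank. It is \emph{pure} if, for some integers $a$ and
$b\geq1$, the matrix of $z^a\tau^b$ in some basis is invertible over
$\cR^\inte$; its slope is then $-a/b$. We quote Theorem 1.7.1 and
Proposition 1.2.6 of \cite{Ke}.

\begin{thm}[Kedlaya]\label{thm:kedlaya}
\leavevmode
\begin{enumerate}
\item Every $\sigma$-module has a filtration by saturated
$\sigma$-submodules whose successive quotients are pure, with strictly
increasing slopes.
\item If $b\geq1$, $\Theta$ is a square matrix over $\cR^\inte$, and $v$
is a vector over $\cR$ with $v=\Theta\sigma^b(v)$, then $v$ has entries
in $\cR^\bd$.
\end{enumerate}
\end{thm}

To use this theorem we must carry submodules from the outer boundary of
the disc to its centre.

\begin{lem}\label{lem:inward}
Let $\Psi\in GL_n(\cA^\mer)$, and let $\mathcal L\subset\cR^n$ be a
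saturated submodule of rank one which is stable under
$x\mapsto\Psi\varphi(x)$. Then $\mathcal L$ has a generator
$x\in(\cA^\mer)^n$ with $\Psi\varphi(x)=\alpha\pi^mx$, for some
$\alpha\in F_\infty^\times$ and $m\in\Z$.
\end{lem}

\begin{proof}
We first check that if $u\in\operatorname{Frac}\cR$ and
$\varphi(u)\in\operatorname{Frac}\cA_\rho$, then
$u\in\operatorname{Frac}\cA_{\rho^s}$. We have
\[ \cA_\rho=\bigoplus_{i=0}^{s-1}\pi^i\varphi(\cA_{\rho^s})
\qquad\text{and}\qquad\cR=\bigoplus_{i=0}^{s-1}\pi^i\varphi(\cR). \]
Write $\varphi(u)=\sum\pi^i\varphi(a_i)/\sum\pi^i\varphi(b_i)$ with
$a_i,b_i\in\cA_{\rho^s}$. Clearing denominators and using the second
decomposition, we find that $a_i=ub_i$ for all $i$. Some $b_i$ is
non-zero, which proves the assertion.

Let $x'$ be the vector spanning $\mathcal L\otimes\operatorname{Frac}\cR$
whose first non-zero coordinate is $1$. If $x'$ has coordinates in
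$\operatorname{Frac}\cA_\rho$, then so does $\varphi(x')$, because it is
proportional to $\Psi^{-1}x'$ and has a coordinate equal to $1$. Hence
$x'$ has coordinates in $\operatorname{Frac}\cA_{\rho^s}$. By induction
$x'$ is meromorphic on the whole punctured disc. As divisors are
principal, it has a multiple $x\in\cA^n$ whose coordinates have no common
zero. This $x$ generates $\mathcal L$.

The coordinates of $\Psi\varphi(x)$ have no common zero either, so
$\Psi\varphi(x)=\lambda x$ with $\lambda\in\cA^\times$. The Newton
polygon of $\lambda$ has a single vertex, so $\lambda=\alpha\pi^m\lambda'$
with $\alpha\in F_\infty^\times$ and $\lambda'\in1+\pi k[[z,\pi]]$.
Multiplying $x$ by the unit $\prod_{j\geq0}\varphi^j(\lambda')$, we may
assume that $\lambda'=1$.

Let $\|x\|_\rho$ denote the supremum norm on the circle $|\pi|=\rho$. We
have $\varphi(x)=\alpha\pi^m\Psi^{-1}x$, and $\Psi^{-1}$ is meromorphic
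at $0$. So there is $c\geq0$ with
$\|x\|_{\rho^s}\leq\rho^{-c}\|x\|_\rho$ for all $\rho\leq1/2$. It follows
that $\rho^c\|x\|_\rho$ does not increase when $\rho$ is replaced by
$\rho^s$. It is thus bounded along a sequence of radii tending to $0$,
and $x$ has a pole of order at most $c$ at the origin.
\end{proof}

\begin{prop}\label{prop:algebraize}
If $D_{\barF}$ is pure of weight $w$, then $N\cong M^\an$ for a pure
$A$-motive $M$ of weight $w$.
\end{prop}

\begin{proof}
Choose a basis as in Proposition \ref{prop:entire}. Then $T$ and $\Phi$
lie in $GL_r(\cA^\mer)$, and $T$ makes $\cR^r$ into a $\sigma$-module.

Let $\cP\subset\cR^r$ be a saturated $\sigma$-submodule of rank $d\geq1$
and slope $\mu$. Apply Lemma \ref{lem:inward} to $\Psi=\Phi^{(d)}$ and
$\mathcal L=\wedge^d\cP$. We obtain a decomposable eigenvector of
$\Phi^{(d)}$ over $F_\infty$, so that $\alpha=\delta(E)$ for a submodule
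$E\subset D_{F_\infty}$ of rank $d$. Since $\alpha\pi^m$ is the
determinant of $\tau^f$ on $\cP$, we have
$\operatorname{ord}_z\alpha=fd\mu$, that is, $|\alpha|=s^{-d\mu}$. The
purity of $D_{\barF}$ and Corollary \ref{cor:algebraic} give $\mu\geq-w$,
with equality for $\cP=\cR^r$.

It follows that the filtration of Theorem \ref{thm:kedlaya}(1) has a
single step. So there are integers $a$ and $b\geq1$ with $a/b=w$, and
there is $g\in GL_r(\cR)$, such that $T'=g^{-1}T\sigma(g)$ satisfies
\[ \Theta:=z^aT'\sigma(T')\cdots\sigma^{b-1}(T')\in GL_r(\cR^\inte). \]
We have $T'=\Theta\,\sigma^b(T')\,\sigma(\Theta)^{-1}$, so
$T'\in GL_r(\cR^\bd)$ by Theorem \ref{thm:kedlaya}(2).

We now work over $K$ again. Use $g$ to glue the trivial bundle on the
affine line to the trivial bundle on a small disc around $\infty$. By
GAGA the resulting bundle on the projective line is algebraic, and its
algebraic sections over the affine line form a free $K[t]$-module. A
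basis of this module gives a factorization $g=g_1g_2$ with
$g_1\in GL_r(H)$ and $g_2\in GL_r(\cR^\bd)$. The matrix
\[ T''=g_1^{-1}T\sigma(g_1)=g_2T'\sigma(g_2)^{-1} \]
and its inverse are meromorphic on the projective line, with poles only
at $\theta$ and $\infty$. Therefore
$T''\in GL_r(K[t][(t-\theta)^{-1}])$. It defines an $A$-motive $M$, and
$g_1$ gives an isomorphism $M^\an\cong N$. The lattice
$\Lambda=g_2K[[z]]^r$ satisfies $\tau^b(\sigma^{b*}\Lambda)=t^a\Lambda$,
so $M$ is pure of weight $w$.
\end{proof}

\begin{prop}\label{prop:ff}
The functor $M\mapsto M^\an$ is fully faithful on pure $A$-motives of
weight $w$.
\end{prop}

\begin{proof}
Faithfulness is clear. Let $M$ and $M'$ be pure of weight $w$, choose
bases over $K[t]$, and let $G$ be the matrix of a non-zero morphism
$M^\an\to M'^\an$. Then $G=\Phi'\varphi(G)\Phi^{-1}$, where $\Phi$ and
$\Phi'$ are invertible over $\cA^\mer$. By Lemma \ref{lem:eigen}(4) the
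entries of $G$ lie in $k[t]((\pi))\cap\cA^\mer=H$.

In the definition of purity we may take the same $b$, and $c=t^a$, for
both motives. The two lattices have bases whose coordinates are Laurent
polynomials in $z$. In these bases the matrices $\Theta,\Theta'$ of
$z^a\tau^b$ are invertible over $\cR^\bd\cap K[[z]]=\cR^\inte$, and the
matrix $G'$ of our morphism satisfies
$G'=\Theta'\sigma^b(G')\Theta^{-1}$. By Theorem \ref{thm:kedlaya}(2),
$G'$ has entries in $\cR^\bd$, and hence so does $G$. An entire function
which is meromorphic at $\infty$ is a polynomial.
\end{proof}

As an illustration, take $k=\F_q$, any $n\geq1$, and
\[ T=\begin{pmatrix}1&\pi^{-1}\\0&(t-\theta)^n\end{pmatrix}. \]
The first basis vector spans a submodule with $\delta=1$. Any other
submodule of rank one would give a Laurent series $u$ with
$\varphi(u)+\pi^{-1}=(t-\theta)^nu$, and comparing the orders of the
poles shows that there is none. So $D_{\barF}$ is pure of weight $n/2$.
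Proposition \ref{prop:algebraize} produces a pure motive of rank $2$ and
weight $n/2$ whose Frobenius weights are $0$ and $n$. Thus there are
analogues of the Tate curve in which the gap between the two weights is
any positive integer.

\section{Proof of Theorems \ref{thm:wm} and \ref{thm:converse}}
\label{sec:proof}

If $A=\F_q[t]$, then Theorem \ref{thm:wm} follows from Proposition
\ref{prop:Dpure} and Corollary \ref{cor:compare}. Theorem
\ref{thm:converse}, with $\Sigma=\Sigma(N)$, follows from Theorem
\ref{thm:wm}, Corollary \ref{cor:compare}, and Propositions
\ref{prop:algebraize} and \ref{prop:ff}. We reduce the general case to
this one by restriction of scalars.

Let $t\in A$ be such that $Q$ is a finite separable extension of
$Q_0=\F_q(t)$, say of degree $e$, and put $A_0=\F_q[t]$ and
$\gp_0=\gp\cap A_0$. The only place of $Q$ above the pole of $t$ is
$\infty$, and on $Q_0$ we have $|\;|=|\;|_0^e$, where $|t|_0=q$. Since
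$t-\gamma(t)\in J$, an $A$-motive or analytic $A$-motive $M$ may be
regarded as a motive $M_0$ for $A_0$, with an action of $A$.

An $A$-motive $M$ is pure of weight $w$ if and only if $M_0$ is pure of
weight $w/e$. Indeed, after replacing $b$ by a multiple we may take $c$
to be a power of $t$. A lattice for $M$ is then a lattice for $M_0$, and
if $\Lambda$ is a lattice for $M_0$ then $\cO_\infty\Lambda$ is one for
$M$.

If $\ell$ lies above a prime $\ell_0\neq\gp_0$ of $A_0$, then
$V_{\ell_0}(M_0)$ is the sum of the $V_{\ell'}(M)$ for $\ell'|\ell_0$.
Hence $V_\ell(M)\otimes_{Q_\ell}\barQ_\ell$ is the summand of
$V_{\ell_0}(M_0)\otimes_{Q_{0,\ell_0}}\barQ_\ell$ on which $A$ acts
through its inclusion in $\barQ_\ell$.

We first treat Theorem \ref{thm:wm}. Given $\ell\neq\gp$, choose
$t\notin\gp$ with a simple zero at $\ell$. Then $Q/Q_0$ is separable and
$\ell_0\neq\gp_0$. A subrepresentation $W$ of
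$V_\ell(M)\otimes\barQ_\ell$ is also one of
$V_{\ell_0}(M_0)\otimes\barQ_\ell$. So $\det(\Frob|W)$ is algebraic, and
each conjugate $\delta$ satisfies
$|\delta|=|\delta|_0^e\leq s^{w\dim W}$. When $W$ is the whole space, the
same inequality for the dual of $M$ shows that equality holds.

We turn to Theorem \ref{thm:converse}. Fix one $t$ as above, and let
$\Sigma$ be the set of primes of $A$ lying above $\Sigma(N_0)$. A
morphism of motives for $A$ is the same as a morphism of motives for
$A_0$ which commutes with $A$, so full faithfulness follows from
Proposition \ref{prop:ff}. Theorem \ref{thm:wm} shows that (2) implies
(1).

Suppose that (1) holds for some $\ell\notin\Sigma$. Put $F=k(t)$ and fix
a $Q_0$-embedding $\barF\hookrightarrow\barQ_\ell$. The action of $A$
gives a decomposition
\[ D(N_0)_{\barF}=\bigoplus_jD_j, \]
where $j$ runs over the $Q_0$-embeddings $Q\hookrightarrow\barF$ and $A$
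acts on $D_j$ through $j$. Let $j_0$ be the embedding which induces the
natural inclusion of $Q$ in $\barQ_\ell$. If $E\subset D_{j_0}$ is a
submodule of rank $d\geq1$, then Proposition \ref{prop:EtoW} gives a
subrepresentation $W$ of $V_\ell(N)\otimes\barQ_\ell$ of dimension $d$
with $\det(\Frob|W)\in k^\times\delta(E)$. Because $C$ is geometrically
connected, $Q\otimes_{Q_0}F=Q\otimes_{\F_q}k$ is a field. So
$\operatorname{Aut}(\barF/F)$, acting on coefficients, permutes the $D_j$
transitively. In particular each $D_j$ has the same rank as $N$, and $W$
is the whole space when $E=D_{j_0}$.

The $e$-th power of any extension of $|\;|_0$ to $\barF$ restricts to
$|\;|$ on $j_0(Q)$. Condition (1) therefore shows that $D_{j_0}$ is pure
of weight $w/e$. The group $\operatorname{Aut}(\barF/F)$ also permutes
the extensions of $|\;|_0$, so every $D_j$ is pure of weight $w/e$, and
so is their sum. By Proposition \ref{prop:algebraize} we have
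$N_0\cong M_0^\an$ for a pure $A_0$-motive $M_0$ of weight $w/e$.

By Proposition \ref{prop:ff} the action of $A$ on $N_0$ comes from an
action on $M_0$. This makes $M_0$ into a finitely generated torsion free
module $M$ over the Dedekind domain $A_K$, so $M$ is projective. The map
$\tau$ is an isomorphism away from the primes of $A_K$ which divide
$t-\gamma(t)$. The rings $A_K$ and $\widehat A_K$ have the same
$(t-\gamma(t))$-adic completion, and $N$ is an analytic $A$-motive, so
$\tau$ is also an isomorphism at all of those primes except $J$. Thus $M$
is an $A$-motive. It is pure of weight $w$, and $M^\an\cong N$. \qed

\end{document}
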